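\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calJ}{\mathcal{J}}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ed}{ed}

\begin{document}
\title[Elements of prime order in Cremona groups]{On elements of prime order and simple subgroups in Cremona groups of arbitrary rank}
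\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field of characteristic $0$. We prove that a simple finite group scheme over $k$ acting faithfully on $\bbP^n_k$ by birational transformations has a faithful linear representation of dimension at most $\binom{2n+1}{n}$. In particular, the prime orders of elements of $\Cr_n(\bbQ)$ are less than $4^n$. We also show that exponential growth is unavoidable: there are simple commutative group schemes acting on $\bbP^n_\bbQ$ which embed in no $\bbQ$-torus of dimension less than $2^{n/3-o(n)}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Cr_n(k)$ be the group of birational automorphisms of $\bbP^n_k$. For a prime $\ell$ different from the characteristic of $k$, put $t_\ell=[k(\zeta_\ell):k]$. Dolgachev and Iskovskikh \cite{DI} found that the prime orders occurring in $\Cr_2(k)$ are those occurring in two-dimensional $k$-tori. The condition is $\phi(t_\ell)\le 2$, where $\phi$ is the Euler function. Over $\bbQ$ it says that $\ell\le 7$. Serre asked whether the inequality $\phi(t_\ell)\le n$, valid for $n$-dimensional tori, holds for $\Cr_n(k)$. He also asked for Minkowski-type bounds in higher rank \cite[\S 6]{Serre}.

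The proof in \cite{DI} depends on the classification of minimal rational surfaces. In arbitrary rank, the results of Prokhorov and Shramov \cite{PS} and Birkar \cite{Birkar} show that the finite subgroups of $\Cr_n(\bbQ)$ have bounded order, but they give no value for the bound. The same holds for the bounds on dimensions of faithful representations derived from them in \cite{DHU}. Zaitsev \cite{Zaitsev} obtained an explicit bound for $n=3$. Haution \cite{Haution} bounded explicitly, for all $n$, the exponent $s$ in the order $\ell^s$ of an element; this does not restrict $\ell$. We know of no published explicit bound on $\ell$ for any $n\ge 4$.

We give such a bound in every rank. Put
$$N(n)=\binom{2n+1}{n}=\dim H^0(\bbP^n,-K_{\bbP^n})<4^n.$$

\begin{theorem}\label{prime}
Let $k$ be a field of characteristic $0$. If $\Cr_n(k)$ contains an element of prime order $\ell$, then $t_\ell\le N(n)$. The same is true for the group of birational automorphisms of any geometrically rationally connected $k$-variety of dimension $n$.
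\end{theorem}

This is a special case of a theorem on group schemes. A \emph{finite $k$-group} $G$ is a finite group $G(\bar k)$ with a continuous action of $\Gamma_k=\Gal(\bar k/k)$. It is \emph{simple} if it has exactly two $\Gamma_k$-stable normal subgroups. A \emph{birational action} of $G$ on a variety $X$ is a $\Gamma_k$-equivariant homomorphism $G(\bar k)\to\Bir(X_{\bar k})$. The finite subgroups of $\Cr_n(k)$ correspond to the faithful actions on $\bbP^n_k$ of constant groups, those on which $\Gamma_k$ acts trivially.

\begin{theorem}\label{main}
Let $X$ be a smooth projective geometrically rationally connected variety of dimension $n$ over a field $k$ of characteristic $0$. Let $G$ be a simple finite $k$-group with a faithful birational action on $X$. Assume that $G$ is commutative or that $X(k)\neq\emptyset$. Then $G$ has a faithful linear representation over $k$ of dimension at most $N(n)$. If $G$ is commutative, it embeds in a $k$-torus of dimension at most $N(n)$.
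\end{theorem}

So a comparison with tori is possible in every rank, if the dimension of the torus is allowed to be exponential in $n$. The next theorem shows that it must be allowed to be exponential, even for $X=\bbP^n_\bbQ$.

\begin{theorem}\label{example}
Let $d\ge4$ be even, $g=\frac12(d-1)(d-2)$ and $n=3g-3$. There is a simple commutative finite $\bbQ$-group $G$, with a faithful birational action on $\bbP^n_\bbQ$, such that
\begin{itemize}
\item[(i)] every faithful representation of $G$ over $\bbQ$ has dimension at least $4^g-1$;
\item[(ii)] every $\bbQ$-torus containing $G$ has dimension at least $\phi(2^g+1)$.
\end{itemize}
\end{theorem}

The groups in Theorem \ref{example} are not constant. We do not determine the true growth of $t_\ell$ in Theorem \ref{prime}, and we do not treat positive characteristic.

The proof of Theorem \ref{main} uses neither the minimal model program, nor boundedness of Fano varieties, nor the classification of finite simple groups. As in the classical method of successive adjoints, we choose a linear system $V\subset H^0(X,L)$ of least degree on which $G$ acts nontrivially. Then $G$ acts trivially on $H^0(X,K_X+L)$. If $\dim V>N(n)$, we attach to a generic point of $X$ two canonical nontrivial filtrations of $V$. The first shows that $H^0(X,K_X+L)\ne0$. The second is then $G$-invariant, which contradicts the irreducibility of $V$.

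Several ingredients come from elsewhere. Playing a canonical destabilizing filtration against irreducibility is an idea of Kempf \cite{Kempf}. Our functions on filtrations are relatives of the Ding functional, whose convexity is due to Berndtsson \cite{Ber}. Algebraic proofs of such convexity statements by means of Musta\c{t}\u{a}'s summation formula \cite{Mustata} were given in \cite{XZ} and \cite{BLXZ}. The count of orders of vanishing that produces $N(n)$ is modelled on \cite{Fujita} and \cite{FO}.

From now on $k$ has characteristic $0$, and varieties are geometrically integral.

\section{Minimal rationally connected $G$-varieties}\label{minimal}

Let $G$ be a finite $k$-group acting birationally on $X$. The action is regular on the normalization in $k(X)$ of a projective model of $k(X)^G$. By functorial resolution \cite[Chapter 3]{KollarRes}, it is regular on a smooth projective model, and invariant ideal sheaves can be principalized equivariantly. We will also use the Lang--Nishimura lemma: if a smooth variety with a $k$-point has a rational map to a projective $k$-scheme, then that scheme has a $k$-point.

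Fix a simple finite $k$-group $G$. Consider the smooth projective geometrically rationally connected $k$-varieties with a faithful regular action of $G$. If $G$ is not commutative, consider only those with a $k$-point. We call such a variety \emph{minimal} if its dimension is the smallest possible. This dimension is positive. A smooth projective equivariant birational model of a minimal variety is again minimal.

\begin{lemma}\label{finite}
Let $X$ be minimal and let $\psi:X\dashrightarrow Y$ be a dominant equivariant rational map over $k$. If $G$ acts nontrivially on $Y$, then $\psi$ is generically finite.
\end{lemma}

\begin{proof}
The action on $Y$ is faithful because $G$ is simple. A smooth projective equivariant model of $Y$ is geometrically rationally connected, and it has a $k$-point if $X$ has one. Hence $\dim Y\ge\dim X$.
\end{proof}

\begin{proposition}\label{system}
Suppose that minimal varieties exist. Then there are a minimal variety $X$, a $G$-linearized line bundle $L$ on $X$, and a nontrivial irreducible subrepresentation $V\subset H^0(X,L)$ such that
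\begin{itemize}
\item[(i)] $V$ has no base points;
\item[(ii)] $G$ acts trivially on $H^0(X,K_X+L)$;
\item[(iii)] if $\dim V>1$, the morphism defined by $V$ is generically finite.
\end{itemize}
\end{proposition}

\begin{proof}
Let $X_0$ be minimal and let $C$ be a free rational curve on $(X_0)_{\bar k}$. Then $K_{X_0}\cdot C<0$, and $D\cdot C\ge0$ for every effective divisor $D$ (see \cite[II.3]{KollarRat}).

Consider the $G$-linearized line bundles $L_0$ on $X_0$ such that $G$ acts nontrivially on $H^0(X_0,L_0)$. They exist: take the pull-back of a sufficiently ample line bundle on $X_0/G$. Choose one for which the nonnegative integer $L_0\cdot C$ is least. The bundle $K_{X_0}+L_0$ is linearized and has smaller degree on $C$, so $G$ acts trivially on its sections.

By complete reducibility, $H^0(X_0,L_0)$ contains a nontrivial irreducible subrepresentation $V$. Let $\pi:X\to X_0$ be an equivariant principalization of its base ideal. Let $F$ be the resulting fixed divisor and put $L=\pi^*L_0-F$. Then (i) holds, and (ii) follows from the equivariant inclusion
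$$H^0(X,K_X+L)\subset H^0(X,K_X+\pi^*L_0)=H^0(X_0,K_{X_0}+L_0).$$

The image $Y$ of the morphism defined by $V$ is geometrically irreducible and spans the ambient projective space. An element of $G(\bar k)$ acting trivially on $Y$ therefore acts on $V_{\bar k}$ as a scalar. If $\dim V>1$, this cannot happen for all elements, since $V$ is irreducible. Now Lemma \ref{finite} gives (iii).
\end{proof}

Assume in the rest of this section that $k$ is a countable subfield of $\bbC$. A point $x\in X(\bbC)$ is \emph{generic} if it lies in no proper closed subset defined over $k$, or equivalently over $\bar k$. Then $k(x)\cong k(X)$, and $k(x)$ is the fixed field of $\Aut(\bbC/k(x))$. The group $G(\bbC)$ preserves the set of generic points, and $\Aut(\bbC/k)$ acts on it transitively. If a subvariety $Z\subset X_\bbC$ contains a generic point, then a very general point of $Z$ is generic.

\begin{lemma}\label{irred}
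Let $X$ be minimal, let $x\in X(\bbC)$ be generic, and let $V$ be an irreducible representation of $G$ over $k$. A subspace of $V_\bbC$ stable under both $G(\bbC)$ and $\Aut(\bbC/k(x))$ is equal to $0$ or $V_\bbC$.
\end{lemma}

\begin{proof}
Let $r$ be the dimension of the subspace, and let $S$ be the fixed locus of $G$ in the Grassmannian of $r$-dimensional subspaces of $V$. The subspace is defined over $k(x)$, so it gives a rational map $X\dashrightarrow S$ over $k$. It suffices to show that $S(k)\neq\emptyset$.

If $G$ is not commutative, this follows from the Lang--Nishimura lemma. If $G$ is commutative, then $V_{\bar k}$ is a sum of distinct characters, so $S$ is finite. Since $X$ is geometrically integral, the image of the map is a $k$-point.
\end{proof}

\section{Filtrations and adjoint linear systems}\label{filtrations}

In this section there is no group and the ground field is $\bbC$. Let $X$ be a smooth projective variety of dimension $n\ge1$ and let $L$ be a big line bundle on $X$. Let $V\subset H^0(X,L)$ be a subspace of dimension $N$ without base points. For $0\neq f\in V$ we denote by $D_f$ the divisor of $f$. We fix a rational number $\theta$ with $0<\theta<1$.

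We use multiplier ideals and the vanishing theorems of Kawamata--Viehweg and Nadel as in \cite[Chapter 9]{Laz}. For a nef line bundle $A$ and an effective $\bbQ$-divisor $B$, put
$$W_A(B)=H^0\bigl(X,\calO_X(K_X+L+A)\otimes\calJ(B)\bigr).$$
The following lemma is a version of the summation formula \cite{Mustata} for global sections. Its proof is close to the argument of Jow and Miller \cite{JM}.

\begin{lemma}\label{sum}
Let $f$, $h$ and $f+h$ be nonzero elements of $V$. Let $0<a\le\theta$ be rational, and let $\Delta\sim_\bbQ(\theta-a)L$ be an effective $\bbQ$-divisor. Then
$$W_A(\Delta+aD_{f+h})\subset\sum_{b\in[0,a]\cap\bbQ}W_A\bigl(\Delta+bD_f+(a-b)D_h\bigr).$$
\end{lemma}

\begin{proof}
Let $\pi:Y\to X$ be a common log resolution of $\Delta+D_f+D_h+D_{f+h}$ and of the ideal generated by $f$ and $h$. Then
$$\pi^*D_f=F+P,\qquad \pi^*D_h=F+R,\qquad \pi^*D_{f+h}\ge F,$$
where $F,P,R$ are effective and the supports of $P$ and $R$ are disjoint. Put $B_0=\pi^*\Delta+aF$ and $M=K_Y+\pi^*(L+A)-\lfloor B_0\rfloor$. The left-hand side of the assertion is contained in $H^0(Y,M)$. For $0\le b\le a$ put
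$$P_b=\lfloor B_0+bP\rfloor-\lfloor B_0\rfloor,\qquad R_b=\lfloor B_0+(a-b)R\rfloor-\lfloor B_0\rfloor.$$
These are effective divisors with disjoint supports. The term with index $b$ on the right-hand side is $W_b=H^0(Y,M-P_b-R_b)$. Since $(1-\theta)L+A$ is nef and big, the Kawamata--Viehweg theorem gives $H^1(Y,M-P_b-R_b)=0$ for rational $b$. Hence the restriction map
\begin{equation}\label{onto}
H^0(Y,M)\to H^0(P_b,M|_{P_b})\oplus H^0(R_b,M|_{R_b})
\end{equation}
is surjective.

Choose rational numbers $0=b_0<\dots<b_r=a$ such that $P_b$ and $R_b$ are constant on each open interval $(b_{j-1},b_j)$. Choose a rational number $c_j$ in this interval. The integral part is continuous from the right, so $P_{c_j}=P_{b_{j-1}}$ and $R_{c_j}=R_{b_j}$.

Let $s\in H^0(Y,M-P_{b_{j-1}})$. By \eqref{onto}, there is $s'\in H^0(Y,M)$ which agrees with $s$ on $P_{b_j}$ and vanishes on $R_{b_j}$. Since $P_{b_{j-1}}\le P_{b_j}$, we have $s'\in W_{c_j}$. Thus
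$$H^0(Y,M-P_{b_{j-1}})\subset W_{c_j}+H^0(Y,M-P_{b_j}).$$
As $P_0=0$ and $R_a=0$, these inclusions give $H^0(Y,M)\subset W_{c_1}+\dots+W_{c_r}+W_a$.
\end{proof}

A \emph{filtration} of $V$ is a function $\chi:V\setminus\{0\}\to\bbR$ such that $\chi(cf)=\chi(f)$ for $c\in\bbC^*$ and $\chi(f+h)\ge\min\{\chi(f),\chi(h)\}$. The subspaces $\{\chi\ge c\}\cup\{0\}$ form the \emph{flag} of $\chi$. A basis $f_1,\dots,f_N$ is \emph{adapted} to $\chi$ if
$$\chi\Bigl(\sum c_if_i\Bigr)=\min\{\chi(f_i):c_i\ne0\}.$$
Any real numbers $\chi(f_i)$ define a filtration by this formula. Any two filtrations have a common adapted basis. The numbers
$$E(\chi)=\frac1N\sum_i\chi(f_i),\qquad Q(\chi)=\sum_i\chi(f_i)^2$$
do not depend on the adapted basis.

Consider finite formal sums $B=\sum_j a_jD_{h_j}$, where $0\ne h_j\in V$ and the $a_j$ are nonnegative rational numbers with sum $\theta$. Put $\chi(B)=\sum a_j\chi(h_j)$. For $x\in X$, we call $B$ \emph{$(A,x)$-admissible} if some section in $W_A(B)$ does not vanish at $x$ as a section of $K_X+L+A$. In this case $(X,B)$ is klt at $x$.

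Assume that $x$ is not a base point of $|K_X+L+A|$. Then admissible sums exist, because $\calJ(\theta D_h)=\calO_X$ for general $h\in V$. Define
$$\beta_{A,x}(\chi)=\sup\{\chi(B): B\text{ is $(A,x)$-admissible}\}.$$

\begin{lemma}\label{basis}
Let $f_1,\dots,f_N$ be any basis adapted to $\chi$. Then $\beta_{A,x}(\chi)$ is the supremum of $\sum a_i\chi(f_i)$ over the admissible sums of the form $\sum a_iD_{f_i}$.
\end{lemma}

\begin{proof}
Let $B=\sum a_jD_{h_j}$ be admissible, with all $a_j>0$. Suppose that the expansion of some $h_j$ involves more than one basis vector. Write $h_j=f+h$, where $f$ is one term of the expansion. Then $\chi(f)$ and $\chi(h)$ are at least $\chi(h_j)$. By Lemma \ref{sum}, for some $b$ we can replace $a_jD_{h_j}$ by $bD_f+(a_j-b)D_h$ and keep the sum admissible. This does not decrease $\chi(B)$. After finitely many such steps only basis vectors remain.
\end{proof}

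\begin{proposition}\label{canonical}
Assume that $x$ is not a base point of $|K_X+L+A|$.
\begin{itemize}
\item[(i)] The function $\Phi_{A,x}=\beta_{A,x}-\theta E+Q$ attains its minimum at a unique filtration $\chi_{A,x}$.
\item[(ii)] If $N>N(n)$ and $\theta(n+2/N)>n$, then $\chi_{A,x}$ is not constant.
\end{itemize}
\end{proposition}

\begin{proof}
We drop the subscripts.

(i) Since $|\beta|$ and $|E|$ are at most $\sqrt Q$, the function $\Phi$ is bounded below. Let $\chi,\chi'$ be filtrations, with values $\lambda_i,\lambda_i'$ on a common adapted basis. Their uniform distance is $\delta=\max|\lambda_i-\lambda'_i|$. Let $\chi''$ be the filtration with the same adapted basis and with values $\frac12(\lambda_i+\lambda_i')$. By Lemma \ref{basis}, $\beta$ is a supremum of linear functions of the values on this basis. So it is convex in them, and
\begin{equation}\label{convex}
\Phi(\chi'')\le\tfrac12\bigl(\Phi(\chi)+\Phi(\chi')\bigr)-\tfrac14\delta^2.
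\end{equation}
Hence a minimizing sequence is uniformly Cauchy, and its limit is a filtration. Using common adapted bases, we see that $\beta$, $E$ and $Q$ are continuous for the uniform distance. So the limit is a minimizer. It is unique by \eqref{convex}.

(ii) For a constant filtration $c$ we have $\Phi(c)=Nc^2\ge0$. It suffices to find a filtration at which $\Phi$ is negative.

Consider the filtration $\ord_x$ by the order of vanishing at $x$. In an adapted basis, the number of elements of order $j$ is at most the number of monomials of degree $j$ in $n$ variables. There are $N(n)$ monomials of degree at most $n+1$. Their average degree is $n$, as one sees by homogenizing them and using the symmetry of the $n+1$ variables. All other monomials have degree at least $n+2$. Since $N>N(n)$, we get $E(\ord_x)\ge n+2/N$.

On the other hand, a divisor which is klt at $x$ has multiplicity less than $n$ there. Hence $\beta(\ord_x)\le n<\theta E(\ord_x)$. As $\beta$ and $E$ are positively homogeneous of degree $1$ and $Q$ is quadratic, $\Phi(s\cdot\ord_x)<0$ for small $s>0$.
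\end{proof}

We will use two choices of $A$. One is $A=0$. The other is $A=nH$, where $H$ is very ample. In the second case the sheaves $\calO_X(K_X+L+A)\otimes\calJ(B)$ are globally generated, by Nadel vanishing and Castelnuovo--Mumford regularity. So $\beta_{nH,x}$ is defined for all $x$, and $B$ is admissible if and only if $(X,B)$ is klt at $x$. In particular nothing depends on $H$, and we write simply $\beta_x$, $\Phi_x$ and $\chi_x$ in this case.

\begin{proposition}\label{nonvanishing}
Suppose that the morphism defined by $V$ is quasi-finite at $x$, and let $\chi$ be a filtration. Then at least one of the following holds:
\begin{itemize}
\item[(i)] $H^0(X,K_X+L)\neq0$;
\item[(ii)] there is a subvariety $Z\ni x$ of positive dimension such that $\beta_y(\chi)=\beta_x(\chi)$ for general $y\in Z$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose a basis $f_i$ adapted to $\chi$, and put $\lambda(a)=\sum a_i\chi(f_i)$. Let $\Sigma\subset\bbR^N$ be the simplex given by $a_i\ge0$ and $\sum a_i=\theta$. For $y\in X$, let $\Pi_y$ be the set of $a\in\Sigma$ such that $(X,\sum a_iD_{f_i})$ is log canonical at $y$.

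Fix a log resolution $\pi:Y\to X$ of $\sum D_{f_i}$. Then $\Pi_y$ is the rational polytope defined in $\Sigma$ by the inequalities
\begin{equation}\label{lc}
\sum_i a_i\ord_S(\pi^*D_{f_i})\le1+\ord_S(K_{Y/X}),
\end{equation}
where $S$ runs over the components of $K_{Y/X}+\sum\pi^*D_{f_i}$ with $y\in\pi(S)$. Some $f_i$ does not vanish at $y$, so $\Pi_y$ contains a point which gives a klt pair at $y$. By convexity, the rational points with this property are dense in $\Pi_y$. Lemma \ref{basis} now gives $\beta_y(\chi)=\max_{\Pi_y}\lambda$.

Let $a$ be a vertex of $\Pi_x$ at which $\lambda$ is maximal, and put $B=\sum a_iD_{f_i}$. If $(X,B)$ is klt at $x$, put $Z=X$. Otherwise let $Z$ be the minimal log canonical centre of $(X,B)$ through $x$. It is contained in every log canonical centre through $x$ \cite[Proposition 1.5]{Kawamata}.

For general $y\in Z$, the polytope $\Pi_y$ is defined by the inequalities \eqref{lc} with $Z\subset\pi(S)$. These are among the inequalities defining $\Pi_x$, and the remaining ones are strict at $a$. Therefore $\Pi_y$ and $\Pi_x$ coincide near $a$. A local maximum of a linear function on a convex set is a global one, so $\beta_y(\chi)=\lambda(a)=\beta_x(\chi)$. If $\dim Z>0$, we obtain (ii).

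Suppose that $Z=\{x\}$. The sections in $V$ vanishing at $x$ have $x$ as an isolated base point. Let $D$ be the divisor of a general such section, and put
$$B'=(1-\delta)B+\tfrac12(1-\theta)D,$$
where $\delta>0$ is small and rational. By Bertini's theorem on $Y$, the pair $(X,B')$ is klt in a punctured neighbourhood of $x$. A divisor over $X$ with centre $x$ and log discrepancy $0$ for $(X,B)$ has negative log discrepancy for $(X,B')$. Thus $x$ is an isolated point of the scheme defined by $\calJ(B')$. Since $L-B'$ is nef and big, Nadel vanishing shows that the sections of $K_X+L$ on this scheme lift to $X$. This gives (i).
\end{proof}

\section{Moduli spaces of vector bundles of rank 2}

In this section we prove Theorem \ref{example}. The group will be the $2$-torsion of a Jacobian. Let $d\ge 4$ be even and $g=\frac12(d-1)(d-2)$.

\begin{lemma}\label{curve}
There is a smooth plane curve $C$ of degree $d$ over $\bbQ$, with a rational point $P$, such that the image of $\Gamma_\bbQ$ in the automorphism group of $J(C)[2]$ is $\Symp_{2g}(\bbF_2)$.
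\end{lemma}

\begin{proof}
Let $U$ be the space of smooth plane curves of degree $d$, and let $U_P$ be the subspace of curves through $P=(0:0:1)$. Since $d$ is even, the monodromy group of the universal curve $\mathcal C\to U$ over $\bbC$ is $\Symp_{2g}(\bbZ)$, by a theorem of Beauville \cite{Beauville}. The map $\mathcal C\to U$ has connected fibres, and $\mathcal C\to\bbP^2$ is a fibre bundle with fibre $U_P$ and simply connected base. So both maps $\pi_1(U_P)\to\pi_1(\mathcal C)\to\pi_1(U)$ are surjective.

It follows that the Galois group of the $2$-torsion over $\bbQ(U_P)$ contains $\Symp_{2g}(\bbF_2)$. It equals this group because it preserves the Weil pairing. As $U_P$ is open in a projective space over $\bbQ$, Hilbert's irreducibility theorem gives the curve.
\end{proof}

Put $G=J(C)[2]$ and $\Lambda=\calO_C((2g-1)P)$. Let $M$ be the moduli space of stable bundles of rank $2$ on $C$ with determinant $\Lambda$. It is a smooth projective variety over $\bbQ$ of dimension $3g-3$, and $G$ acts on it by tensor product. The next lemma is well known (see \cite{Newstead} and \cite{NR}). We recall the argument in order to keep track of the ground field.

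\begin{lemma}\label{moduli}
The variety $M$ is rational over $\bbQ$, and $G$ acts on it faithfully.
\end{lemma}

\begin{proof}
Every bundle $\mathcal E\in M(\bbC)$ has Euler characteristic $1$, so it has a nonzero section. Suppose that a section vanishes on a divisor $D$ of degree $j$. By stability $j\le g-1$, and $\mathcal E$ is a nonsplit extension of $\Lambda(-D)$ by $\calO_C(D)$. The space of these extensions has dimension $3g-2-2j$. So such bundles depend on at most $3g-3-j$ parameters, and the nonzero sections of a general $\mathcal E$ have no zeros.

Thus the classifying map
$$\bbP^{3g-3}=\bbP\bigl(\Ext^1(\Lambda,\calO_C)\bigr)\dashrightarrow M,$$
which is defined over $\bbQ$, is dominant. Its fibre over a general $\mathcal E$ is in bijection with the projective space of $H^0(\mathcal E)$. The fibre is finite for dimension reasons, so it is a single point. Hence the map is birational.

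If $\mathcal E\otimes\eta\cong\mathcal E$ for a nontrivial $\eta\in G(\bbC)$, then $\mathcal E$ is the direct image of a line bundle on the double cover of $C$ defined by $\eta$. This cover has genus $2g-1<3g-3$. So $\eta$ does not fix a general point of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
By Lemma \ref{moduli}, $G$ has a faithful birational action on $\bbP_\bbQ^{3g-3}$. The Weil pairing identifies the character group $\hat G$ with $G(\bar\bbQ)$. The symplectic group is transitive on nonzero vectors. Hence $G$ is simple, and every nontrivial representation over $\bbQ$ contains all $4^g-1$ nontrivial characters. This proves (i).

Let $q=2^g$. On $\bbF_{q^2}$ the form $\textup{Tr}_{\bbF_q/\bbF_2}(uv^q+u^qv)$ is alternating and nondegenerate. It is preserved by multiplication by an element of order $q+1$. So, by Lemma \ref{curve}, some $\gamma\in\Gamma_\bbQ$ has on $\hat G$ an eigenvalue of order $q+1$ in $\bar\bbF_2^*$.

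Suppose that $G$ is contained in a $\bbQ$-torus $T$. Then $\hat G$ is a quotient of the character lattice $\hat T$. The characteristic polynomial of $\gamma$ on $\hat T$ is a product of cyclotomic polynomials. Modulo $2$, one of them, say the $m$-th, has a root of order $q+1$. Therefore $q+1$ divides $m$, and $\dim T\ge\phi(m)\ge\phi(q+1)$. This proves (ii).
\end{proof}

For instance, $d=6$ gives a group acting on $\bbP^{27}_\bbQ$ which lies in no $\bbQ$-torus of dimension less than $800$.

\section{The main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The variety, the group, the action and the rational point, if there is one, are defined over a finitely generated subfield of $k$. The group is simple over this subfield, and the conclusion is preserved by field extensions. So we may assume that $k$ is a countable subfield of $\bbC$.

Since $N(n)$ increases with $n$, we may replace $X$ by a minimal variety. Let $X$, $L$ and $V$ be as in Proposition \ref{system}, and put $n=\dim X$ and $N=\dim V$. The representation $V$ is faithful because $G$ is simple. If $G$ is commutative, $V_{\bar k}$ is a sum of distinct characters. Then the centralizer of $G$ in $\GL(V)$ is a $k$-torus of dimension $N$ containing $G$. It remains to prove that $N\le N(n)$.

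Suppose that $N>N(n)$. By Proposition \ref{system}, the morphism defined by $V$ is generically finite, so $L$ is big. Choose a rational number $\theta<1$ with $\theta(n+2/N)>n$. We apply Section \ref{filtrations} to $X_\bbC$ and $V_\bbC$.

\smallskip
\emph{Step 1: $H^0(X,K_X+L)\ne0$.} The function $\Phi_x$ is defined in terms of the klt condition at $x$. Hence its formation commutes with the actions of $G(\bbC)$ and $\Aut(\bbC/k)$. By uniqueness, so does the formation of its minimizer $\chi_x$. In particular, the minimum of $\Phi_x$ has the same value $\mu$ at all generic points.

Fix a generic point $x$. The flag of $\chi_x$ is stable under $\Aut(\bbC/k(x))$, so it is defined over $k(x)$. It determines a rational map $\psi$ over $k$ from $X$ to a variety of partial flags in $V$. For every generic point $y$, the flag of $\chi_y$ is $\psi(y)$. As generic points are dense, $\psi$ is $G$-equivariant.

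By Proposition \ref{canonical}(ii), the flag $\psi(x)$ contains a subspace other than $0$ and $V_\bbC$. By Lemma \ref{irred}, this subspace is not stable under $G(\bbC)$. So $G$ acts nontrivially on the image of $\psi$, and $\psi$ is generically finite by Lemma \ref{finite}. All generic points lie in the open set where $\psi$ is quasi-finite. Therefore only finitely many generic points $y$ satisfy $\chi_y=\chi_x$.

Now apply Proposition \ref{nonvanishing} to $x$ and $\chi_x$. In case (ii), a very general point $y\in Z$ is generic and satisfies $\Phi_y(\chi_x)=\Phi_x(\chi_x)=\mu$. Thus $\chi_x$ minimizes $\Phi_y$, and so $\chi_y=\chi_x$. This would hold for infinitely many $y$, which is impossible. Hence we are in case (i).

\smallskip
\emph{Step 2: the contradiction.} By Step 1, the generic point $x$ is not a base point of $|K_X+L|$. So Proposition \ref{canonical} applies with $A=0$ and gives a nonconstant filtration $\chi_{0,x}$.

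By Proposition \ref{system}(ii), $G$ acts trivially on $H^0(X,K_X+L)$. For $\sigma\in G(\bbC)$ and any $B$ we therefore have
$$W_0(\sigma B)=\sigma W_0(B)=W_0(B).$$
Thus the set of $(0,x)$-admissible sums is stable under $G(\bbC)$, although the point $x$ is not fixed. This set is also stable under $\Aut(\bbC/k(x))$. Hence both groups preserve the function $\Phi_{0,x}$, and with it the flag of its unique minimizer $\chi_{0,x}$. This contradicts Lemma \ref{irred}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prime}]
Apply Theorem \ref{main} to the constant group $\bbZ/\ell$ and a smooth projective model of the variety. A matrix of order $\ell$ over $k$ has at least $t_\ell$ distinct eigenvalues.
\end{proof}

\begin{corollary}\label{factors}
Every composition factor of a finite subgroup of $\Cr_n(k)$ is isomorphic to a subgroup of $\GL_{N(n)}(k)$.
\end{corollary}

\begin{proof}
A subquotient $G_1/G_2$ acts faithfully on the field $k(\bbP^n)^{G_2}$. A smooth projective model of this field is geometrically rationally connected and has a $k$-point.
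\end{proof}

\begin{remark}
The bound $N(1)=3$ is attained by the icosahedral group acting on $\bbP^1_\bbC$. Besides resolution and vanishing theorems, the proof uses characteristic $0$ through the fact that an image of a rationally connected variety carries free rational curves. This fails for inseparable maps.
\end{remark}

\section{The case of the field of rational numbers}

For $k=\bbQ$ we have $t_\ell=\ell-1$, and Theorem \ref{prime} takes the following form.

\begin{theorem}
If $\Cr_n(\bbQ)$ contains an element of prime order $\ell$, then $\ell\le\binom{2n+1}{n}+1$.
\end{theorem}

For $n=1,2,3,4,5$ this gives $\ell\le 3,\,11,\,31,\,127,\,463$. The exact value for $n=2$ is $7$, by \cite{DI}.

Let $\rho(n)$ be the least integer such that every simple finite $\bbQ$-group with a faithful birational action on $\bbP^n_\bbQ$ has a faithful representation over $\bbQ$ of dimension at most $\rho(n)$. Let $\tau(n)$ be the least integer such that every commutative group of this kind embeds in a $\bbQ$-torus of dimension at most $\tau(n)$.

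\begin{theorem}
As $n\to\infty$,
$$4^{\,n/3-O(\sqrt n)}\le\rho(n)<4^n,\qquad 2^{\,n/3-O(\sqrt n)}\le\tau(n)<4^n.$$
\end{theorem}

\begin{proof}
The upper bounds follow from Theorem \ref{main}. Both functions are nondecreasing, since $\bbP^n\times\bbP^1$ is rational. Consecutive dimensions $\frac32d(d-3)$ in Theorem \ref{example} differ by $O(\sqrt n)$. Together with the inequality $\phi(m)\ge m/(1+\log_2m)$, this gives the lower bounds.
\end{proof}

Finally, a finite group of essential dimension $n$ over $k$ acts faithfully on a $k$-unirational variety of dimension $n$. So Theorem \ref{main} gives, for every prime $\ell\ge5$,
$$\ed_\bbQ(\bbZ/\ell)>\log_4(\ell-1),\qquad \ed_\bbC\bigl(\PSL_2(\bbF_\ell)\bigr)>\log_4\frac{\ell-1}{2}.$$
Lower bounds for essential dimension without explicit constants were deduced from the Jordan property by Reichstein \cite{Reichstein}.

\end{document}
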